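\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{ques}[defn]{Question}
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[defn]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
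\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\ord}{ord}

\title[A uniform bound for the number of fibrations]{A uniform bound for the number of fibrations of Calabi--Yau threefolds and fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the number of fibrations of a Calabi--Yau manifold of dimension three or four, counted up to automorphisms, is bounded by an absolute constant. In higher dimension, we bound the number of fibrations in abelian varieties or K3 surfaces in terms of the dimension alone, provided that good minimal models exist in the dimension of the base. Both results rest on a bound, valid in every dimension, for the number of polarised models of given degree of a klt Calabi--Yau pair with $h^1(\cO)=h^2(\cO)=0$. This bound depends only on the dimension, the index and the degree.
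\end{abstract}

\maketitle

\section{Introduction}

The fibrations of a projective variety correspond to certain faces of its nef cone. A Fano manifold has finitely many of them by the Cone Theorem. When the canonical class is trivial there can be infinitely many, as happens for the fibre product of two general rational elliptic surfaces. The cone conjecture of Morrison and Kawamata \cite{Mor93,Kaw97} predicts that they nevertheless form finitely many orbits under the automorphism group. For threefolds, this finiteness problem was studied by Oguiso \cite{Ogu93,Ogu01}. We are interested in its uniform version.

\begin{defn}
A \emph{Calabi--Yau manifold} is a simply connected smooth projective variety $X$ of dimension $n\geq 3$ with $K_X\sim 0$ and $H^0(X,\Omega_X^p)=0$ for $0<p<n$. A \emph{fibration} is a surjective morphism $f:Y\to Z$ with connected fibres between normal projective varieties such that $0<\dim Z<\dim Y$. Two fibrations are \emph{isomorphic} if they are identified by isomorphisms of their total spaces and of their bases.
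\end{defn}

The isomorphism classes of fibrations with total space $X$ are thus the $\Aut(X)$-orbits of the corresponding faces.

\begin{ques}\label{ques}
Is the number of isomorphism classes of fibrations of a Calabi--Yau manifold bounded in terms of its dimension?
\end{ques}

For K3 surfaces the number of classes is finite \cite{Ste85}, but it is not bounded. Indeed, there are genera of even negative definite binary lattices containing arbitrarily many isometry classes $M_1,\dots,M_k$. If $U$ is the hyperbolic plane, the lattices $U\oplus M_i$ are all isometric. A K3 surface with this Picard lattice has elliptic fibrations whose fibre classes $F_i$ satisfy $F_i^\perp/F_i\simeq M_i$, and no two of them are isomorphic. On Calabi--Yau threefolds, multiple fibrations are very common; see the census in \cite{AGGL17}.

Two kinds of results bear on Question \ref{ques}. The first concerns boundedness. Elliptic Calabi--Yau threefolds are bounded by Filipazzi--Hacon--Svaldi \cite{FHS25}, and elliptic fourfolds are studied in \cite{FX26}. Engel--Filipazzi--Greer--Mauri--Svaldi \cite{EFGMS25} proved birational boundedness for abelian and symplectic fibrations in every dimension, as well as the boundedness of fibred Calabi--Yau threefolds. These results do not say how often a given variety occurs in a bounded family. The second kind concerns one variety at a time. Szendr\H{o}i \cite{Sze99} showed that a Calabi--Yau threefold has finitely many polarisations of given degree up to automorphisms, and Serebrennikov \cite{Ser26a,Ser26b} extended this to klt Calabi--Yau pairs and their crepant models. Combined with boundedness, this gives finiteness statements for each variety, with no control as the variety varies.

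Our main theorem answers Question \ref{ques} in dimensions three and four.

\begin{thmx}\label{thm_A}
There is an integer $N$ such that every Calabi--Yau manifold of dimension three or four has at most $N$ fibrations up to isomorphism.
\end{thmx}

Neither the cone conjecture for these manifolds nor the boundedness of all Calabi--Yau manifolds is assumed. In arbitrary dimension we can treat two classes of fibres, and we can count over all minimal models at once. We denote by $\mathrm{GMM}_d$ the statement that every projective lc pair of dimension at most $d$ with real boundary and pseudoeffective log canonical divisor has a good minimal model. It is classical for $d\leq 3$. A proof for all $d$ has been announced by OpenAI (see \cite[Section 1]{Xu26}); we keep it as an explicit hypothesis.

\begin{thmx}\label{thm_B}
Let $0<d<n$ be integers and assume $\mathrm{GMM}_d$. There is an integer $N(n,d)$ with the following property. For every Calabi--Yau manifold $X$ of dimension $n$, there are at most $N(n,d)$ isomorphism classes of fibrations $Y\to Z$ such that $Y$ is a minimal model of $X$, $\dim Z=d$, and the general fibre is an abelian variety or a K3 surface.
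\end{thmx}

In particular, the number of minimal models of a Calabi--Yau threefold which carry a fibration is bounded by an absolute constant. Both theorems are deduced from the following uniform version of the results of Szendr\H{o}i and Serebrennikov. The terminology is explained in Section \ref{sect_prel}.

\begin{thmx}\label{thm_C}
Let $n,I,v$ be positive integers. There is an integer $N(n,I,v)$ such that every klt Calabi--Yau pair $(X,\Delta)$ of dimension $n$ with
\[I(K_X+\Delta)\sim 0\quad\text{and}\quad H^1(X,\cO_X)=H^2(X,\cO_X)=0\]
has at most $N(n,I,v)$ polarised crepant models of degree at most $v$, up to isomorphism.
\end{thmx}

F.~Xu \cite{Xu26} proved, assuming $\mathrm{GMM}_n$, the cone conjecture for rationally connected klt Calabi--Yau pairs and their boundedness for fixed index. Theorem \ref{thm_C} makes the resulting finiteness of models uniform. For an analogous statement in general type, see \cite{MST20}.

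\begin{corx}\label{cor_D}
Assume $\mathrm{GMM}_n$. The number of isomorphism classes of crepant models of a rationally connected klt Calabi--Yau pair $(X,\Delta)$ of dimension $n$ with $I(K_X+\Delta)\sim0$ is bounded in terms of $n$ and $I$.
\end{corx}

The main point in the proof of Theorem \ref{thm_C} is that, in a suitable family, no fibre has more polarised models than the geometric generic fibre. Every polarised model of a special fibre deforms, because $H^2(\cO)$ vanishes. Distinct models remain distinct, by an argument in the style of Matsusaka--Mumford \cite{MM64}. The geometric generic fibre is abstractly isomorphic to a very general fibre, so the finiteness theorem for a single complex variety bounds the whole family.

To apply this to fibrations, we need them to be bounded up to isomorphism. We obtain this from their birational boundedness by the method of \cite{FHS25}, using Zhu's theorem \cite{Zhu26} and the finiteness of relative minimal models \cite{Li23,Fau26}. Fibrations of a fourfold over a curve are not covered by these results and need a separate argument.

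Our constants are not effective. In dimension at least five, we do not settle Question \ref{ques} beyond the fibrations of Theorem \ref{thm_B}.

\subsection*{Organization}
Section \ref{sect_prel} fixes the terminology and states the finiteness and boundedness theorems that we use. Section \ref{sect_fam} deals with families of Calabi--Yau pairs. Theorem \ref{thm_C} and Corollary \ref{cor_D} are proved in Section \ref{sect_gen}. Section \ref{sect_bdd} establishes the boundedness of the fibrations to be counted, and Theorems \ref{thm_A} and \ref{thm_B} are proved in Section \ref{sect_proof}.

\subsection*{Conventions}
Varieties are defined over $\C$, except for generic and geometric generic fibres. Points are closed unless they are called generic. Boundaries have rational coefficients. A minimal model is projective, $\Q$-factorial and terminal.

\section{Preliminaries}\label{sect_prel}

\subsection{Crepant models}

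A \emph{klt Calabi--Yau pair} is a projective klt pair $(X,\Delta)$ with $\Delta\geq0$ and $K_X+\Delta\sim_\Q0$. We call it \emph{regular} if $H^1(X,\cO_X)=H^2(X,\cO_X)=0$. On a regular pair, numerical and $\Q$-linear equivalence of $\Q$-Cartier divisors coincide. A pair is \emph{terminal} if all exceptional divisors over it have positive discrepancy.

\begin{defn}
A \emph{crepant model} of $(X,\Delta)$ is a klt Calabi--Yau pair $(Y,\Delta_Y)$ which is crepant birational to $(X,\Delta)$. A \emph{polarised crepant model} is a triple $(Y,\Delta_Y,[A])$, where $[A]$ is the numerical class of an ample Cartier divisor on a crepant model. Its \emph{degree} is $A^{\dim Y}$. The birational map to $X$ is not part of the data. We denote by $\nu_v(X,\Delta)$ the number of isomorphism classes of polarised crepant models of degree at most $v$.
\end{defn}

The number $\nu_v$ and the condition $I(K_X+\Delta)\sim0$ are crepant birational invariants. So is regularity, since klt singularities are rational.

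\begin{rmk}\label{rmk_term}
Let $(X,\Delta)$ be $\Q$-factorial and terminal, and let $(Y,\Delta_Y,[A])$ be a polarised crepant model. A prime divisor on $Y$ has nonpositive discrepancy, so it also appears on $X$. Hence a crepant map $X\dashrightarrow Y$ is a birational contraction, and it is an isomorphism in codimension one if $(Y,\Delta_Y)$ is terminal. The pullback $L$ of $A$ to $X$ is big and movable, and $H^0(X,mL)=H^0(Y,mA)$ for all $m\geq0$.
\end{rmk}

\begin{thm}[Serebrennikov - \cite{Ser26a}, see also Theorem 4.1 - \cite{Ser26b}]\label{thm_ser}
Let $(X,\Delta)$ be a klt Calabi--Yau pair and let $v>0$. Up to isomorphism, only finitely many crepant models $(Y,\Delta_Y)$ carry an ample Cartier divisor of degree at most $v$. On each of them, the classes of such divisors form finitely many $\Aut(Y,\Delta_Y)$-orbits. In other words, $\nu_v(X,\Delta)<\infty$.
\end{thm}

We also need the following consequence of the relative cone conjecture.

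\begin{thm}[Corollary B - \cite{Fau26}, see also \cite{Li23}]\label{thm_rel}
Let $\cX\to\cZ$ be a projective surjective morphism with connected fibres between normal quasi-projective varieties. Assume that $\cX$ is $\Q$-factorial and terminal, that $K_\cX\equiv_\cZ0$, and that the very general fibre is an abelian variety or a K3 surface. Then $\cX$ has finitely many small $\Q$-factorial modifications over $\cZ$, up to isomorphism over $\cZ$.
\end{thm}

\subsection{Boundedness}

\begin{defn}\label{def_bdd}
A \emph{marked fibration} is a fibration $f:Y\to Z$ together with a very ample divisor $H$ on $Z$. A set of marked fibrations with $\dim Y=n$ is \emph{bounded} if there is a number $v$ such that each $Y$ carries a very ample divisor $A$ with
\[A^n\leq v\quad\text{and}\quad A^{n-1}\cdot f^*H\leq v.\]
\end{defn}

By the usual Chow variety argument, this means that the marked fibrations occur as fibres of finitely many projective families $\cY\to\cZ\to T$, each equipped with a relatively very ample line bundle $\cH$ on $\cZ$; see \cite[Section 2.5]{Zhu26}.

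\begin{thm}[Main theorem - \cite{Zhu26}]\label{thm_zhu}
Fix positive integers $n,I,w,r$. Consider the marked fibrations $(f:Y\to Z,H)$ such that
\begin{enumerate}
\item $Y$ underlies an $n$-dimensional klt Calabi--Yau pair $(Y,B)$ with $I(K_Y+B)\sim0$,
\item $Y$ carries an $f$-ample $\Q$-Cartier integral divisor of volume at most $w$ on the general fibre,
\item $H^{\dim Z}\leq r$.
\end{enumerate}
They form a bounded set.
\end{thm}

Zhu's conclusion is that the couples $(Y,\Supp(B+f^*H))$ are log bounded. The form above follows by taking $H$ general in its linear system, so that $f^*H$ is reduced.

\begin{thm}[Theorem 1.4 - \cite{Xu26}]\label{thm_rc}
Fix $d$ and $I$, and assume $\mathrm{GMM}_d$. The rationally connected klt Calabi--Yau pairs $(Z,B)$ of dimension $d$ with $I(K_Z+B)\sim0$ form a log bounded family.
\end{thm}

Let $\mathfrak F_n$ be the set of fibrations $f:Y\to Z$ such that $Y$ is a minimal model of an $n$-dimensional Calabi--Yau manifold and the general fibre is an abelian variety or a K3 surface. Such a $Y$ is isomorphic in codimension one to a Calabi--Yau manifold, so it is an irreducible Calabi--Yau variety. The base $Z$ is rationally connected by \cite[Theorem 14]{KL09}. We use the theorem of \cite{EFGMS25} in the form which bounds the fibration along with its total space.

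\begin{thm}[Engel--Filipazzi--Greer--Mauri--Svaldi - \cite{EFGMS25}]\label{thm_efgms}
The set $\mathfrak F_n$ is birationally bounded. That is, there are finitely many projective families $\cW\to\cZ\to T$ such that each member of $\mathfrak F_n$ is identified with some $W_t\to Z_t$ by birational maps of the total spaces and of the bases.
\end{thm}

\begin{cor}\label{cor_efgms}
There are integers $w$ and $I$, depending only on $n$, such that the following holds for every $f:Y\to Z$ in $\mathfrak F_n$.
\begin{enumerate}
\item The generic fibre of $f$ carries an ample divisor of volume at most $w$.
\item $Z$ underlies a klt Calabi--Yau pair $(Z,B)$ with $I(K_Z+B)\sim0$.
\end{enumerate}
\end{cor}

\begin{proof}
We treat one family from Theorem \ref{thm_efgms}. By Noetherian induction, we may assume that $T$ is irreducible and that the points coming from $\mathfrak F_n$ are dense, and we may replace $T$ by a variety \'etale over it. After resolving, $\cW$ and $\cZ$ are smooth over $T$. Let $W\to V$ be the geometric generic member. By the invariance of plurigenera and Hodge numbers, $W$ has a nonzero canonical form $\omega$, unique up to scaling, and the general fibre of $W\to V$ is birational to an abelian variety or to a K3 surface.

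The generic fibre of $W\to V$ therefore has a unique minimal model, which is a K3 surface or a torsor under an abelian variety. Choose an ample divisor on it and spread these data out over $T$. This proves (1), because the generic fibre of $f$ is the unique minimal model of the generic fibre of $W_t\to Z_t$.

For (2), consider the klt-trivial fibration $(W,-\operatorname{div}\omega)\to V$. Over the generic point of $V$ it is crepant to one with zero boundary. By \cite[Theorem 3.3 and the proof of Theorem 4.1]{Amb05}, there are a smooth model $V^+$ of $V$ to which the moduli part descends, and an effective $\Q$-divisor $G$ on $V^+$ which is $\Q$-linearly equivalent to the moduli part, such that $(V^+,B^++G)$ is sub-klt. Here $B^+$ is the discriminant. Choose $I$ with $I(K_{V^+}+B^++G)\sim0$ and spread out again.

If $t$ corresponds to $f:Y\to Z$, let $B$ be the crepant transform of $B_t^++G_t$ on $Z$. Then $(Z,B)$ is sub-klt and $I(K_Z+B)\sim0$. The discriminant b-divisor is a crepant birational invariant, so $B$ is the sum of the discriminant of $f$ and the trace of the pullback of $G_t$. Both are effective.
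\end{proof}

\section{Families of regular Calabi--Yau pairs}\label{sect_fam}

In this section we recall from \cite{FHS25,Xu26} how movable divisors behave in families, and we show that crepant birational self-maps specialise.

\begin{defn}
A \emph{good family} is a flat projective morphism $\pi:(\cX,\cD)\to T$ to a smooth affine variety such that
\begin{enumerate}
\item $(\cX,\cD)$ is $\Q$-factorial and terminal, and $K_{\cX/T}+\cD\sim_\Q0$;
\item every fibre $(X_t,D_t)$ is a $\Q$-factorial terminal regular Calabi--Yau pair, and $\pi$ admits a fibrewise log resolution;
\item the restriction $N^1(\cX/T)_\Q\to N^1(X_t)_\Q$ is an isomorphism for every $t\in T$.
\end{enumerate}
\end{defn}

\begin{lem}\label{lem_good}
Let $\mathfrak S$ be a log bounded set of regular klt Calabi--Yau pairs $(Y,\Delta_Y)$ with $I(K_Y+\Delta_Y)\sim0$. There are finitely many good families such that every member of $\mathfrak S$ receives a crepant birational morphism from a fibre of one of them.

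If the members of $\mathfrak S$ carry a bounded set of marked fibrations $(Y\to Z,H)$, we may also assume that each family factors as $\cX\to\cZ\to T$, with a relatively very ample $\cH$ on the normal variety $\cZ$, in such a way that $(X_t\to Z_t,\cH_t)$ is $(X_t\to Y\to Z,H)$.
\end{lem}

\begin{proof}
Start with a family containing the given data over a dense set of points of an irreducible base $T$. By Noetherian induction, we may replace $T$ by a variety \'etale over it. The members of $\mathfrak S$ are $\frac1I$-lc, so we may assume that the total pair is klt by \cite[Proposition 2.4]{HX15}. After shrinking $T$, all fibres are regular klt Calabi--Yau pairs. By \cite[Proposition 2.9]{Xu26}, an \'etale base change provides a $\Q$-factorial terminal model which restricts to one on each fibre. Shrinking again gives (1) and (2).

The class group of the geometric generic fibre is finitely generated. After a further base change and shrinking, generators are defined on $\cX$ and are $\Q$-Cartier, so that $\cX$ remains $\Q$-factorial. We may also assume that $\pi$ is topologically locally trivial. By regularity, $\Pic(X_t)_\Q=H^2(X_t,\Q)$ for all $t$. The classes of our generators are sections of the local system $R^2\pi_*\Q$. They span a very general stalk, hence every stalk. A section vanishing at one point vanishes everywhere, which completes the proof of (3).

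Each of these operations is a base change or a birational morphism onto the total space, so the map to $\cZ$ is retained.
\end{proof}

\begin{prop}[Lemma 2.12 - \cite{Xu26}, see also Theorem 4.2 - \cite{FHS25}]\label{prop_ext}
Let $(\cX,\cD)\to T$ be a good family, let $t\in T$, and let $\cL$ be a $\Q$-divisor on $\cX$ whose restriction $\cL_t$ is big and movable. Then $\cL$ is big over $T$, its class lies in the closed movable cone of $\cX/T$, and
\[H^0(\cX,m\cL)\longrightarrow H^0(X_t,m\cL_t)\]
is surjective for all sufficiently divisible $m$.
\end{prop}

\begin{rmk}\label{rmk_bc}
In this situation, the section ring of $\cL$ is finitely generated over $T$ by \cite{BCHM10}, applied to $(\cX,\cD+\epsilon E)$ with $0\leq E\sim_\Q\cL$. By cohomology and base change, for sufficiently divisible $m$ the stalk of $\pi_*\cO_\cX(m\cL)$ at $t$ is free, and its formation commutes with every base change from $\cO_{T,t}$. In particular, the fibre at $t$ of the ample model of $\cL$ over $T$ is the ample model of $\cL_t$.
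\end{rmk}

The next lemma is a version for pairs of the theorem of Matsusaka--Mumford \cite{MM64}. The function used in its proof is the weight function of Kontsevich--Soibelman and Musta\c{t}\u{a}--Nicaise \cite{MN15}.

\begin{lem}\label{lem_spec}
Let $R$ be the local ring of a smooth curve at a point $0$, with fraction field $K$. Let $(\cX_R,\cD_R)$ be the pullback of a good family to $\Spec R$, and let $g$ be a crepant birational self-map of $(X_K,D_K)$ over $K$. Then $g$ is an isomorphism at the generic point of $X_0$, and it restricts to a crepant birational self-map of $(X_0,D_0)$.
\end{lem}

\begin{proof}
Let $s$ be a uniformiser of $R$, and let $\omega$ be a generator of $\cO(r(K_{\cX_R/R}+\cD_R))$ for a suitable $r>0$. Since $g$ is crepant, $g^*\omega=c\,\omega$ with $c\in K^\times$. Set $\theta=\omega\otimes(ds/s)^{r}$. If $E$ is a prime divisor over $\cX_R$ with centre in $X_0$, its log discrepancy with respect to $(\cX_R,\cD_R+X_0)$ is $1+\ord_E(\theta)/r$. Define
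\[\operatorname{wt}(E):=\frac{1+\ord_E(\theta)/r}{\ord_E(s)}.\]
By inversion of adjunction this pair is plt. Hence $\operatorname{wt}\geq0$, with equality only for $E=X_0$.

The map $g$ permutes these divisors, and
\[\operatorname{wt}(g(E))=\operatorname{wt}(E)+\ord_0(c)/r.\]
Comparing minima, we find that $\ord_0(c)=0$ and that $g$ fixes the valuation of $X_0$. The induced birational map $g_0$ satisfies $g_0^*(\omega|_{X_0})=c(0)\,\omega|_{X_0}$, so it is crepant.
\end{proof}

\section{From the very general fibre to every fibre}\label{sect_gen}

The number $\nu_v$ makes sense over any algebraically closed field of characteristic zero, and it is unchanged if we transport a pair along an isomorphism of fields. By \cite[Lemma 2.1]{Via13}, a very general fibre of a family is obtained in this way from the geometric generic fibre. The same applies to pairs, as in \cite[Section 6]{Fau26}. Hence, for any family of klt Calabi--Yau pairs over a variety with generic point $\eta$,
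\begin{equation}\label{eq_vial}
\nu_v(X_s,D_s)=\nu_v(X_{\overline\eta},D_{\overline\eta})\quad\text{for very general } s.
\end{equation}

\begin{thm}\label{thm_semi}
Let $(\cX,\cD)\to T$ be a good family and let $\eta$ be the generic point of $T$. For every $v>0$ and every $t\in T$,
\[\nu_v(X_t,D_t)\leq\nu_v(X_{\overline\eta},D_{\overline\eta})<\infty.\]
\end{thm}

\begin{proof}
The finiteness follows from \eqref{eq_vial} and Theorem \ref{thm_ser}. For the first inequality, we may assume that $\dim T>0$. Choose a smooth curve $C\to T$ with a point $0$ mapping to $t$, whose image contains a very general point of $T$. Let $R=\cO_{C,0}$ and $K=\C(C)$. Applying \eqref{eq_vial} over $T$ and over $C$ gives
\[\nu_v(X_{\overline K},D_{\overline K})=\nu_v(X_{\overline\eta},D_{\overline\eta}).\]
We are free to shrink $C$ around $0$ and to replace it by a finite cover.

Let $(Y_i,\Delta_i,[A_i])$, for $1\leq i\leq k$, be pairwise non-isomorphic polarised crepant models of $(X_0,D_0)=(X_t,D_t)$ of degree at most $v$. It suffices to produce $k$ such models of $(X_{\overline K},D_{\overline K})$.

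\smallskip
\emph{Step 1.} We deform each model.

\smallskip
\noindent Fix crepant maps $X_0\dashrightarrow Y_i$ and let $L_i$ be the pullback of $A_i$. It is big and movable by Remark \ref{rmk_term}. Since the family is good, there is a $\Q$-divisor $\cL_i$ on $\cX$ with $\cL_i|_{X_0}\sim_\Q L_i$. For a sufficiently divisible integer $e$, set
\[\cY_i:=\Proj\bigoplus_{m\geq0}H^0(\cX_R,me\cL_i).\]
By Proposition \ref{prop_ext} and Remark \ref{rmk_bc}, $\cY_i$ is flat and projective over $R$ with special fibre $Y_i$. The natural map $\cX_R\dashrightarrow\cY_i$ is defined at the generic point of $X_0$ and restricts to the chosen map $X_0\dashrightarrow Y_i$.

The geometric generic fibre $Y_{i,\overline K}$ is the ample model of the big divisor $\cL_{i,\overline K}$. It is thus a birational contraction of $X_{\overline K}$. With the pushforward of $D_{\overline K}$ as boundary, it is a crepant model of $(X_{\overline K},D_{\overline K})$.

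\smallskip
\emph{Step 2.} We deform each polarisation.

\smallskip
\noindent Since $H^2(Y_i,\cO_{Y_i})=0$, the relative Picard scheme of $\cY_i$ is smooth along the special fibre. After an \'etale base change, $A_i$ therefore extends to a Cartier divisor $\cA_i$ on $\cY_i$. It is relatively ample, and its degree is the same on both fibres. So $\cA_{i,\overline K}$ makes $Y_{i,\overline K}$ a polarised crepant model of degree at most $v$.

The divisor $\cA_i$ and the tautological $\Q$-divisor induced by $\cL_i$ are numerically equivalent on the special fibre, hence on the generic fibre. By regularity they are $\Q$-linearly equivalent there. Moreover, $|e\cL_i|$ has no fixed component on $\cX_R$, because its restriction to $X_0$ has none. Thus
\begin{equation}\label{eq_pull}
\text{the pullback of $\cA_{i,K}$ to $X_K$ is $\Q$-linearly equivalent to $\cL_{i,K}$.}
\end{equation}

\smallskip
\emph{Step 3.} We show that the deformed models are pairwise non-isomorphic.

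\smallskip
\noindent Suppose that those of indices $i$ and $j$ are isomorphic. After a finite base change, the isomorphism is defined over $K$. It induces a crepant birational self-map $g$ of $(X_K,D_K)$. This pair is terminal, so $g$ is an isomorphism in codimension one on $X_K$. By regularity and \eqref{eq_pull}, we have $g^*\cL_{j,K}\sim_\Q\cL_{i,K}$.

By Lemma \ref{lem_spec}, $g$ is an isomorphism in codimension one on $\cX_R$, and it restricts to a crepant map $g_0$ of $(X_0,D_0)$. The only vertical prime divisor of $\cX_R$ is $X_0$, which is principal. Hence $g^*\cL_j\sim_\Q\cL_i$ on $\cX_R$. It follows that $g$ identifies Veronese subrings of the two section rings. It thus induces an isomorphism $\cY_i\to\cY_j$ over $R$ which respects the tautological classes.

On the special fibres, we obtain an isomorphism $Y_i\to Y_j$ under which $[A_i]$ and $[A_j]$ correspond. As a birational map it is induced by $g_0$, so it is crepant and sends $\Delta_i$ to $\Delta_j$. Therefore $i=j$.
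\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_C}]
Let $\mathfrak S$ be the set of regular $n$-dimensional klt Calabi--Yau pairs $(Y,\Delta_Y)$ with $I(K_Y+\Delta_Y)\sim0$ which carry an ample Cartier divisor $A$ with $A^n\leq v$. By \cite{Kol93}, a multiple $A'=mA$ is very ample, with $m$ depending only on $n$. Adjunction on a general curve section gives
\[\Delta_Y\cdot A'^{\,n-1}=-K_Y\cdot A'^{\,n-1}\leq (n-1)A'^{\,n}+2.\]
Since $I\Delta_Y$ is integral, $\mathfrak S$ is log bounded.

Apply Lemma \ref{lem_good}, and let $N(n,I,v)$ be the largest value of $\nu_v$ on the geometric generic fibres of the resulting families. It is finite by Theorem \ref{thm_semi}. If $\nu_v(X,\Delta)\neq0$, then $(X,\Delta)$ is crepant birational to a member of $\mathfrak S$, hence to a fibre of one of these families. Theorem \ref{thm_semi} gives $\nu_v(X,\Delta)\leq N(n,I,v)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_D}]
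A rationally connected klt pair is regular. By Theorem \ref{thm_rc}, there is a number $v=v(n,I)$ such that every crepant model of $(X,\Delta)$ carries a very ample divisor of degree at most $v$. We conclude by Theorem \ref{thm_C}.
\end{proof}

We now pass from polarisations to fibrations.

\begin{cor}\label{cor_count}
Let $\mathfrak B$ be a bounded set of marked fibrations with $n$-dimensional total spaces. There is an integer $N(\mathfrak B)$ such that, for every Calabi--Yau manifold $X$, the fibrations in $\mathfrak B$ whose total space is a minimal model of $X$ form at most $N(\mathfrak B)$ isomorphism classes.
\end{cor}

\begin{proof}
Choose $v$ and divisors $A$ as in Definition \ref{def_bdd}. The Picard numbers of the total spaces are bounded by some $\rho$. By Theorem \ref{thm_C}, there are at most $N(n,1,v)$ possibilities for $(Y,[A])$. Fix one of them. A fibration $f:Y\to Z$ is determined by the curves that it contracts, hence by the nef integral class $M=[f^*H]$. By the Hodge index theorem, the integer-valued quadratic form
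\[Q(x):=2(x\cdot A^{n-1})^2-A^n\,(x^2\cdot A^{n-2})\]
on the lattice $N^1(Y)$ is positive definite. We have $Q(M)\leq2v^2$. Distinct lattice points are at distance at least one for $Q$, so comparing volumes of balls leaves at most $(3v+1)^\rho$ possibilities for $M$.
\end{proof}

\section{Boundedness of fibrations}\label{sect_bdd}

The proof of the next proposition follows the method of \cite{FHS25}. It will matter in Section \ref{sect_proof} that the divisor on the base is an arbitrary very ample divisor of bounded degree.

\begin{prop}\label{prop_bdd}
Fix $n$ and $r$. The marked fibrations $(f:Y\to Z,H)$ with $f\in\mathfrak F_n$ and $H^{\dim Z}\leq r$ form a bounded set.
\end{prop}

\begin{proof}
\emph{Step 1.} We bound one model of $Y$ over $Z$.

\smallskip
\noindent By Corollary \ref{cor_efgms}.(1), there is an integral divisor on $Y$ which is ample of volume at most $w$ on the generic fibre. Let $Y'\to Z$ be its ample model over $Z$, which exists by \cite{BCHM10}. Then $Y'$ is a crepant model of $Y$ with $K_{Y'}\sim0$ and the same generic fibre. By Theorem \ref{thm_zhu}, the marked fibrations $(Y'\to Z,H)$ are bounded.

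Apply Lemma \ref{lem_good} to them. It is enough to treat one of the resulting families $\cX\to\cZ\to T$. Its boundary is zero, since the varieties $Y'$ are canonical. Let $t$ be a point corresponding to $Y'\to Z$. The generic fibre of $Y'\to Z$ is smooth, so it is unchanged by the crepant morphism $X_t\to Y'$. Smooth projective deformations of abelian varieties and K3 surfaces are of the same kind, so Theorem \ref{thm_rel} applies to $\cX\to\cZ$. Let $\cX^1,\dots,\cX^k$ represent the small $\Q$-factorial modifications of $\cX$ over $\cZ$.

\smallskip
\emph{Step 2.} We show that $Y$ is isomorphic over $Z$ to the fibre at $t$ of some $\cX^j$.

\smallskip
\noindent The varieties $X_t$ and $Y$ are $\Q$-factorial, and they are isomorphic in codimension one over $Z$ by Remark \ref{rmk_term}. Let $U\subset N^1(\cX/T)_\Q$ be the set of classes whose restriction to $X_t$ is the strict transform of an ample class on $Y$. This set is nonempty and open. It is stable under adding positive multiples of the pullback of $\cH$.

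Take $\cL\in U$. By Proposition \ref{prop_ext}, it is big over $T$ and lies in the closed movable cone. An $\cL$-MMP with scaling over $\cZ$ therefore consists of flops, and it terminates by \cite{BCHM10}. We obtain a small $\Q$-factorial modification $\cX^+$ on which $\cL$ is nef over $\cZ$. Add to $\cL$ a small multiple of a divisor which is relatively ample on $\cX^+$, and then a large multiple of the pullback of $\cH$. The new class still lies in $U$, and it is ample on $\cX^+$ over $T$.

Thus $\cX^+$ is the ample model of a class in $U$. By Remark \ref{rmk_bc}, its fibre at $t$ is the ample model of the restricted class, which is $Y$. This identification is compatible with the birational maps from $X_t$, so it is an isomorphism over $Z$. Finally, $\cX^+$ is isomorphic over $\cZ$ to some $\cX^j$.

Hence $(Y\to Z,H)$ is a fibre of one of the finitely many families $(\cX^j\to\cZ,\cH)$.
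\end{proof}

To handle fibrations over a curve, we will factor them through a surface and use the following lemma.

\begin{lem}\label{lem_surf}
For every $I$ there is a number $r$ with the following property. Let $(S,B)$ be a klt Calabi--Yau pair such that $S$ is a rational surface and $I(K_S+B)\sim0$. Let $h:S\to\PP^1$ be a fibration with general fibre $F$. Then $S$ carries a very ample divisor $H$ such that $H^2\leq r$ and $H-F$ is ample.
\end{lem}

\begin{proof}
In this proof, all bounds depend only on $I$. Let $\mu:\widetilde S\to S$ be the minimal resolution and write $K_{\widetilde S}+\widetilde B=\mu^*(K_S+B)$. The coefficients of $\widetilde B$ lie in $[0,1-\frac1I]$. By Theorem \ref{thm_rc}, which in dimension two is due to Alexeev, $\rho(\widetilde S)$ is bounded. We also write $F$ for a general fibre of $h\circ\mu$.

\smallskip
\emph{Step 1.} There is a divisor $D$ on $\widetilde S$ with $0<D\cdot F\leq I$.

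\smallskip
\noindent Since $K_{\widetilde S}\cdot F\leq0$, the genus of $F$ is zero or one. In the first case there is a section. In the second case, the relatively minimal model $S_0$ is a Halphen surface of some index $m$: we have $F\sim-mK_{S_0}$, and $h^0(-kK_{S_0})=1$ for $0\leq k<m$. The pushforward $B_0$ of $\widetilde B$ satisfies $IB_0\in|-IK_{S_0}|$. If $m>I$, then $B_0$ is the unique anticanonical curve, which is impossible since its coefficients are smaller than one. Hence $m\leq I$, and we take for $D$ the pullback of a $(-1)$-curve of $S_0$.

\smallskip
\emph{Step 2.} There is an $h$-ample integral divisor on $S$ of bounded degree on $F$.

\smallskip
\noindent The number of components of reducible fibres of $h\circ\mu$ is bounded in terms of $\rho(\widetilde S)$. Let $C$ be such a component and let $b$ be its coefficient in $\widetilde B$. Then $C^2<0$ and
\[-2\leq(K_{\widetilde S}+C)\cdot C\leq(1-b)C^2\leq C^2/I.\]
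The intersection matrix of a fibre is negative semidefinite, so all its entries are bounded. Write a reducible fibre as $\sum m_jC_j$. The vector $(m_j)$ spans the kernel of this matrix, and the greatest common divisor of the $m_j$ divides $D\cdot F$. Hence the $m_j$ are bounded.

In each reducible fibre, set $d_j=0$ if $C_j$ is contracted by $\mu$. Give the remaining $d_j$ the common positive value for which $\sum m_jd_j=D\cdot F$. This equality ensures that the equations
\[(D+G)\cdot C_j=d_j\]
have a solution $G$ supported on the reducible fibres. Omitting one component from each of them leaves a negative definite system with bounded matrix, so $G$ can be chosen with bounded denominators. The divisor $D+G$ is the pullback of a $\Q$-divisor on $S$ which is positive on every component of every fibre of $h$. A bounded multiple of it is the required divisor.

\smallskip
\emph{Step 3.} We conclude.

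\smallskip
\noindent By Theorem \ref{thm_zhu}, applied to $h$ with a point as divisor on $\PP^1$, there is a very ample divisor $A$ on $S$ with $A^2$ and $A\cdot F$ bounded. We take $H=A+F$.
\end{proof}

\section{Proof of the main theorems}\label{sect_proof}

\begin{proof}[Proof of Theorem \ref{thm_B}]
Let $f:Y\to Z$ be a member of $\mathfrak F_n$ with $\dim Z=d$. The base is rationally connected. By Corollary \ref{cor_efgms}.(2) and Theorem \ref{thm_rc}, it carries a very ample divisor $H$ with $H^d\leq r$, where $r$ depends only on $n$ and $d$. The resulting marked fibrations are bounded by Proposition \ref{prop_bdd}, and Corollary \ref{cor_count} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_A}]
Let $X$ be a Calabi--Yau manifold of dimension three or four. The general fibre of a fibration of $X$ is smooth with trivial canonical bundle. If it has dimension at most two, it is an elliptic curve, an abelian surface or a K3 surface. As $\mathrm{GMM}_3$ holds, Theorem \ref{thm_B} bounds the number of these fibrations by an absolute constant.

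It remains to count the fibrations of a fourfold $X$ over a curve. The curve is $\PP^1$, since $H^1(X,\cO_X)=0$. If $X$ has at most one such fibration, there is nothing to prove. Assume that it has at least two, and let $g:X\to\PP^1$ be any of them. Choose another one $g'$ with different fibres. The morphism $(g,g'):X\to\PP^1\times\PP^1$ is surjective, since otherwise $g$ and $g'$ would both coincide with its Stein factorisation. Hence the Stein factorisation gives fibrations
\[X\xrightarrow{\ f\ }S\xrightarrow{\ h\ }\PP^1,\qquad g=h\circ f,\]
where $S$ is a surface.

The general fibre of $f$ is an abelian or K3 surface, so $f\in\mathfrak F_4$. By Corollary \ref{cor_efgms}.(2), the rational surface $S$ underlies a klt Calabi--Yau pair $(S,B)$ with $I(K_S+B)\sim0$, where $I$ is an absolute constant. Lemma \ref{lem_surf} gives a very ample divisor $H$ on $S$ such that $H^2\leq r$ and $H-h^*\cO_{\PP^1}(1)$ is ample, with $r$ absolute. By Proposition \ref{prop_bdd}, there are an absolute constant $v$ and a very ample divisor $A$ on $X$ such that
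\[A^4\leq v\quad\text{and}\quad A^3\cdot g^*\cO_{\PP^1}(1)\leq A^3\cdot f^*H\leq v.\]
Thus the marked fibrations $(g,\cO_{\PP^1}(1))$ form a bounded set, as $X$ ranges over all Calabi--Yau fourfolds with at least two fibrations over a curve. By Corollary \ref{cor_count}, the number of their isomorphism classes with a given total space is bounded by an absolute constant.
\end{proof}

\end{document}
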